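\documentclass{report}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\vfi}{\varphi}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\ls}{\lesssim}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{The approximate variation and the Glimm--Lax theorem\\ without genuine nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Let $u_t+f(u)_x=0$ be a system of two conservation laws, strictly hyperbolic at $u=0$. If both characteristic fields are genuinely nonlinear, the Glimm--Lax theorem provides a global entropy solution for all initial data of small amplitude. We extend this theorem to fields with inflection points: {\it if, for each field, the first or the second derivative of the characteristic speed along the eigenvector is nonzero at $u=0$, then every measurable $u_0$ with small $\|u_0\|_\infty$ gives rise to a global entropy solution with $\|u\|_\infty\le C\|u_0\|_\infty^{1/2}$.} No invariant regions are assumed. The Jordan variation of the classical proof is replaced by the approximate variation $\{V_\vep\}_{\vep>0}$: we show that $V_\vep(u(t),[x,x+t])\le C\vep^{1-p}$ for some $p<3$. It follows that small periodic data have global periodic solutions, which decay to their mean values. Examples show the scope of the theorem and the need for a nonlinearity assumption.

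\smallskip\noindent
\emph{Mathematics Subject Classification:} Primary 35L65; Secondary 26A45, 35L67.
\end{abstract}

\chapter{Introduction}

By a theorem of Glimm--Lax type we mean a global existence theorem for the Cauchy problem
\begin{equation}\label{e:cl}
u_t+f(u)_x=0,\qquad u(0,\cdot)=u_0,\qquad u(t,x)\in\Rb^2,
\end{equation}
in which only the amplitude of $u_0$ is restricted. Such data may oscillate arbitrarily, so the compactness needed in the proof has to be created by the equation itself. We first recall the assumptions under which \eqref{e:cl} has been solved, and then describe ours.

Let $f$ be smooth near $0$, and let $Df$ have eigenvalues $\lambda_1<\lambda_2$ with smooth eigenvector fields $r_1,r_2$. The $i$-th field is \emph{genuinely nonlinear} near $0$ if
\begin{equation}\label{e:gn}
(r_i\cdot\nabla)\lambda_i(0)\ne0,
\end{equation}
and \emph{linearly degenerate} if $(r_i\cdot\nabla)\lambda_i\equiv0$.

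For fields of these two kinds, Glimm \cite{Gl} solved \eqref{e:cl} when $u_0$ has small Jordan variation, using Helly's selection principle. The restriction on the fields was relaxed by Liu \cite{Liu81} and Iguchi and LeFloch \cite{IL}, and the theorem of Bianchini and Bressan \cite{BB} requires only strict hyperbolicity. All these results keep the assumption of small variation, which excludes even nonconstant periodic data.

Glimm and Lax \cite{GL} discovered that, for two equations, small \emph{amplitude} suffices when both fields satisfy \eqref{e:gn}. An additional hypothesis of theirs on the shock curves was removed by Bianchini, Colombo and Monti \cite{BCM}. Both proofs rest on the spreading of rarefaction waves under \eqref{e:gn}. The same assumption underlies the recent work on uniqueness and traces of such solutions (\cite{CFK}, \cite{Tal}).

Without \eqref{e:gn}, much less is known about data of infinite variation. DiPerna \cite{DP} treated the equations of elasticity with one inflection point by compensated compactness. He used a sign condition which provides bounded invariant regions, and a general system has none. Haspot and Junca \cite{HJ} considered one genuinely nonlinear and one linearly degenerate field, with the nonlinear component of the data of small $3$-variation; see also \cite{BCGJ}. Glass \cite{Glass} allowed data of small $p$-variation, $p\le3/2$, under the assumption $(r_i\cdot\nabla)\lambda_i\ge0$, which rules out a change of convexity. As far as we know, the question whether the Glimm--Lax theorem survives at an inflection point has remained open, apart from systems of special structure.

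In this paper, we answer it for inflection points of the generic kind. We replace \eqref{e:gn} by the condition
\begin{equation}\label{e:N}
(r_i\cdot\nabla)\lambda_i(0)\ne0\quad\text{or}\quad(r_i\cdot\nabla)^2\lambda_i(0)\ne0,\qquad i=1,2,
\end{equation}
and prove the following (Theorem~\ref{t:main}): \emph{under \eqref{e:N}, problem \eqref{e:cl} has a global entropy solution with $\|u\|_\infty\le C\|u_0\|_\infty^{1/2}$ whenever $\|u_0\|_\infty$ is small.}

At an inflection point, even a scalar equation need not regularize bounded data into functions of bounded variation (cf.\ \cite{Mar}). We therefore use the \emph{approximate variation} $V_\vep$, the least variation within uniform distance $\vep$ of a given function. It was introduced by Fra\v nkov\'a \cite{Fr}, and Chistyakov \cite{Ch} made it the basis of a family of pointwise selection principles. It allows us to examine one amplitude at a time, it is additive up to an error $2\vep$, and its finiteness for all $\vep$ gives compactness.

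The proof has three parts. In Chapter~\ref{c:pat}, we show that the waves created by interactions have much smaller approximate variation than the waves that interact. In Section~\ref{s:peak}, we show that a peak of height $\sigma$ and area $M$ lives for a time at most $CM/\sigma^3$, unless shocks of the other family disturb it. These two facts lead only to the bound $V_\vep\le C\vep^{-2}$, which just fails to be enough for Chapter~\ref{c:pat}. The missing power of $\vep$ is gained in Section~\ref{s:dbl}: small shocks dissipate little near an inflection point, and there are few of them away from it.

Several tools are borrowed. The scheme is Glimm's. Our wave fans are an elementary variant of those in \cite{BB}, and the labelling of waves follows Liu \cite{Liu77} and Bianchini and Modena \cite{BM}. That interactions must be estimated globally in time when the variation is infinite was pointed out in \cite{Glass}. Entropies supported in a half-plane are familiar from compensated compactness and from \cite{PT}. For scalar equations, lower bounds on the width of a surviving oscillation are due to Marconi \cite{Mar}. The idea of recovering the amplitude from an integral bound goes back to \cite{GL} and \cite{BCM}.

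\chapter{The approximate variation and its properties}

\section{Notation and terminology}

After linear changes of $u$ and of $(t,x)$, we may assume that $Df(0)=\operatorname{diag}(-1,1)$. We write $\partial_i=\partial/\partial u_i$ and $e_1=(1,0)$. Fix Riemann invariants $(w,z)=u+O(|u|^2)$ with $\nabla w\cdot r_2=\nabla z\cdot r_1=0$. Replacing $w$ by $w+Cw^2$, and similarly for $z$, we arrange that
\begin{equation}\label{e:cvx}
\partial_1^2w(0)>0,\qquad\partial_2^2z(0)>0 .
\end{equation}
For $i=1$, condition \eqref{e:N} says that $\partial_w\lambda_1(0)\ne0$ or $\partial_w^2\lambda_1(0)\ne0$. The reflection $x\mapsto-x$ interchanges the two families. \emph{Every definition and assertion made for one family is understood to be made, by reflection, for the other.}

An \emph{entropy pair} $(\eta,q)$ satisfies $\nabla q=\nabla\eta\,Df$, i.e., $q_w=\lambda_1\eta_w$ and $q_z=\lambda_2\eta_z$. Thus $\eta$ solves a linear hyperbolic equation whose characteristics are the lines $w=\text{const}$ and $z=\text{const}$. Compatible smooth values of $\eta$ may be prescribed on one line of each kind, and the solution of this Goursat problem depends smoothly on parameters (cf.\ \cite[Chapter~XII]{Daf}). In particular, there are pairs $(E,F)$ with $D^2E(0)>0$. We fix any such pair and normalize it by $E(0)=F(0)=0$, $\nabla E(0)=0$. Since $D^2E(0)$ is diagonal, $|F|\le2E$ near $0$.

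An \emph{entropy solution} is a function $u\in C([0,\infty);L^1_{\rm loc})$, with values near $0$, that satisfies \eqref{e:cl} and $E(u)_t+F(u)_x\le0$ in the sense of distributions.

Constants $C,c>0$, and those implied by $\ls$, $\asymp$ and $O(\cdot)$, depend only on the objects just fixed. All states lie in a small neighbourhood of $0$, and $o(1)$ is a quantity which is small with this neighbourhood. Throughout,
\[
p=3-1/1000 .
\]

\section{Properties of the approximate variation}

Let $g$ be a function on $T\subset\Rb$ with values in $\Rb$ or $\Rb^2$, and let $V$ be the Jordan variation. The $\vep$-\emph{variation} of $g$ is
\[
V_\vep(g,T)=\inf\{V(\tilde g,T):|g-\tilde g|\le\vep\text{ on }T\}.
\]
Clearly, $V_{\vep+\vep'}(g+g')\le V_\vep(g)+V_{\vep'}(g')$, where $V_0=V$. A finite sequence and its piecewise linear interpolant have the same $\vep$-variation. We quote the following from \cite[Chapter~2 and Theorem~4.1]{Ch}.

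\begin{lemma}\label{l:Ch}
{\rm(a)} $V_\vep(g,T)$ is nonincreasing in $\vep$ and nondecreasing in $T$, and $\osc g\le V_\vep(g,T)+2\vep$.

{\rm(b)} If a point of $T$ divides it into $T_1$ and $T_2$, then
\[
0\le V_\vep(g,T)-V_\vep(g,T_1)-V_\vep(g,T_2)\le2\vep
\]
whenever the last two variations are finite.

{\rm(c)} A uniformly bounded sequence $\{g_j\}$ with $\limsup_jV_\vep(g_j,T)<\infty$ for all $\vep>0$ has a pointwise convergent subsequence, and the limit $g$ satisfies $V_\vep(g,T)\le\limsup_jV_\vep(g_j,T)$.
\end{lemma}

We also need a dual description. Let $\nu_k(g)$ be Chanturiya's modulus of variation \cite{Chan}, the supremum of the sums of absolute increments of $g$ over $k$ non-overlapping intervals. The sequence $h_k(g)=\nu_k(g)/k$ is nonincreasing. For any nonincreasing sequence $h=\{h_k\}$ of nonnegative numbers, we set
\begin{gather}
\|h\|^2=\sum_kk^{-1/3}h_k^2,\qquad|h|_p=\sup_kk^{1/p}h_k,\qquad n(\vep)=\#\{k:h_k\ge\vep\},\notag\\
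H=\sum_kh_k^3,\qquad G_k=\sum_jh_j^2h_{jk}+\frac Hk\sum_{j\le k}h_j.\label{e:G}
\end{gather}
Finally, we put
\[
[g]^2=\sum_{\vep\in2^{\Zb}}\vep^{4/3}V_\vep(g,T)^{2/3}.
\]
By Lemma~\ref{l:Ch}(b) and Minkowski's inequality in $\ell^{3/2}$, the quantity $[g]^3$ is superadditive as a function of the interval $T$.

\begin{lemma}\label{l:dual}
Let $g$ be a finite sequence or a continuous function on a compact interval, and let $h=h(g)$. Then $n(4\vep)\le V_\vep(g)/2\vep\le n(\vep)$. Consequently,
\[
[g]\asymp\|h\|\qquad\text{and}\qquad\sup_\vep\vep^{p-1}V_\vep(g)\asymp|h|_p^p.
\]
\end{lemma}

\begin{proof}
The first inequality follows from $\nu_k\le V_\vep+2\vep k$. For the second, go from left to right and keep $\tilde g$ constant until $|g-\tilde g|\ge\vep$; then reset $\tilde g$ to $g$. If this produces $k$ jumps, then $h_k\ge\vep$, so $k\le n=n(\vep)$. For $n\ge1$ we get $V(\tilde g)\le\nu_{n+1}<\vep(n+1)\le2\vep n$. For $n=0$ the function $\tilde g$ is constant. It remains to note that $\|h\|^2\asymp\int_0^\infty\vep\,n(\vep)^{2/3}d\vep$ and $|h|_p^p=\sup_\vep\vep^pn(\vep)$.
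\end{proof}

\begin{lemma}\label{l:seq}
If $\|h\|\le1$, then $H\le\|h\|^3$, $\|h\|\ls|h|_p$, $\|G\|\ls\|h\|^3$ and $|G|_p\ls\|h\|^2|h|_p$.
\end{lemma}

\begin{proof}
By monotonicity, $k^{1/3}h_k\le\|h\|$, which gives the first inequality. The second holds because $p<3$. Bounding $h_{jk}^2$ by the mean of $h_i^2$ over $j(k-1)<i\le jk$, we find $\|\{h_{jk}\}_k\|\le j^{-1/3}\|h\|$. Also $|\{h_{jk}\}_k|_p\le j^{-1/3}|h|_p$. This takes care of the first sum in $G_k$. The averaging in the second is bounded for $\|\cdot\|$ by Hardy's inequality, and for $|\cdot|_p$ by direct summation.
\end{proof}

\chapter{Wave patterns and their variation}\label{c:pat}

This chapter involves no geometry: only the order of the waves matters.

\section{Fans}

For $(u,s)$ near $(0,-1)$, define a vector $R(u,s)$ and a number $P(u,s)$ by
\begin{equation}\label{e:RP}
\nabla w\cdot R=1,\qquad(Df(u)-s)R=Pe_1 .
\end{equation}
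They are smooth, with $R(0,s)=e_1$ and $P(0,s)=-1-s$. We have $P=0$ exactly when $s=\lambda_1(u)$, and then $R=\partial u/\partial w$. Hence $\nabla z\cdot R=\chi P$ for a smooth function $\chi(u,s)$.

\begin{definition}
A \emph{$1$-fan of strength} $\al$, with sign $\varsigma$, is a triple $(u,s,v)$ of continuous functions of $\tau\in[0,|\al|]$ such that
\begin{equation}\label{e:fan}
u'=\varsigma R(u,s),\qquad v'=P(u,s),
\end{equation}
$v\ge0$, $v$ vanishes at both ends, and $s$ is nondecreasing and constant on each component of $\{v>0\}$. These components are the \emph{shocks} of the fan, and the zeros of $v$ are its \emph{contact points}. The values $u(0)$ and $u(|\al|)$ are its left and right states. We use the same letter for a fan and its strength, and set
\[
D(\al)=\int v\,d\tau,\qquad\zeta=z(u)-\varsigma\chi(u,s)v,\qquad\rho=-v\,\nabla_u\chi\cdot R .
\]
\end{definition}

Note that $w(u)'=\varsigma$, and that a contact point divides a fan into two fans.

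\begin{lemma}\label{l:fan}
{\rm(a)} Any two states $u^l,u^r$ near $0$ are joined by a $1$-fan followed by a $2$-fan. These fans depend continuously on the states, and their strengths are $O(|u^r-u^l|)$.

{\rm(b)} Along a $1$-fan, $\zeta'=\rho$. Thus the jump of $z$ across it equals $\int\rho=O(D(\al))$. Moreover, $D(\al)\ls|\al|^3\max|\partial_w\lambda_1|$, the maximum being taken along the fan.

{\rm(c)} For a smooth entropy pair, $q(u)'-s\,\eta(u)'=\varsigma\,\partial_1\eta(u)\,v'$. The integral of this expression between two contact points equals $-\int v\,D^2\eta(e_1,R)$.

{\rm(d)} Let $m$ be an interior contact point. Let $(\tilde u,\tilde v)$ solve \eqref{e:fan} with a constant speed $\tilde s$, where $\tilde u(m)=u(m)$, $\tilde v(m)=0$, and $a=\tilde v'(m)$ is small. Then $\tilde v(\tau)\ge a(\tau-m)/2$ for all $\tau\in[0,|\al|]$ with $a(\tau-m)\ge0$.
\end{lemma}

\begin{proof}
(a) Given $s\in C[0,1]$ near $-1$, solve $\dot u=\al R(u,s)$, $u(0)=u^l$. Let $\hat s$ be the derivative of the convex envelope of a primitive of $P(u,s)+s$. Thus $\hat s(t)$ is the supremum over $t_1<t$ of the infimum over $t_2>t$ of the means of $P+s$ on $[t_1,t_2]$. Since $\partial_s(P+s)=o(1)$ and $\al=o(1)$, the map $s\mapsto\hat s$ is a contraction in the uniform norm. Its fixed point, rescaled to $[0,|\al|]$, is a fan in which $v$ is the gap between the primitive and its envelope. (For $\al=0$ we get $s=\lambda_1(u^l)$.)

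The fixed point is Lipschitz in $(\al,u^l)$. As $\nabla z\cdot R=o(1)$, the jump $j_1(\al)$ of $z$ has Lipschitz constant $o(1)$ in $\al$. The same holds for the jump $j_2(\beta)$ of $w$ across the $2$-fan with right state $u^r$ across which $z$ jumps by $\beta$. So the equations $\al=w^r-w^l-j_2(\beta)$, $\beta=z^r-z^l-j_1(\al)$ are solved by contraction.

(b) The identity follows from $z'=\varsigma\chi v'$ and $v\,ds=0$. On a shock, $v''=\varsigma\nabla_uP\cdot R$. Differentiating $P(u,\lambda_1(u))=0$, we find $|v''|\ls|\partial_w\lambda_1|+|v'|$. Since $v'$ has a zero in each shock, $v\ls\sigma^2\max|\partial_w\lambda_1|$ on a shock of length $\sigma$.

(c) Use \eqref{e:RP} and integrate by parts.

(d) Since $v'(m)=0$, we have $s(m)-\tilde s=(1+o(1))a$. So $s-\tilde s$ has one sign between $m$ and $\tau$, and
\[
I=\int_m^\tau(s-\tilde s)\ge(1+o(1))\,a(\tau-m).
\]
By \eqref{e:RP} and \eqref{e:fan}, at the point $\tau$,
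\[
(f(u)-\tilde su)-(f(\tilde u)-\tilde s\tilde u)+\varsigma(\tilde v-v)e_1=\varsigma\int_m^\tau(s-\tilde s)R=\varsigma I(e_1+o(1)).
\]
As $w(u)=w(\tilde u)$, the difference of the first two terms is a multiple of a vector $(o(1),1)$. Comparing second components, we see that this multiple is $o(1)I$. Hence $\tilde v=v+(1+o(1))I$.
\end{proof}

We call the two fans in (a) the \emph{Riemann solution}. For each sign $\varsigma$, the quantities $(w,\zeta,v,P)$ are smooth coordinates in the space of triples $(u,s,v)$. Therefore the solutions of \eqref{e:fan} with constant speed satisfy a smooth system
\begin{equation}\label{e:ode}
w'=\varsigma,\qquad\zeta'=\rho=\Psi_1(w,\zeta,v,v')\,v,\qquad v''=\Psi_2(w,\zeta,v,v').
\end{equation}

\section{Patterns and labels}

A \emph{pattern} is a finite sequence of fans in which the right state of each is the left state of the next. We consider finite sequences of \emph{moves} of two kinds.

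A \emph{splitting} divides a fan at an interior contact point. An \emph{interaction} replaces consecutive fans $\al',\beta',\al'',\beta''$, of families $1,2,1,2$, by the Riemann solution $\al,\beta$ with the same end states. Any of the four incoming fans may be absent. The pattern after $n$ moves is \emph{stage} $n$.

To each family we attach a \emph{string}. This is a segment whose points, called \emph{labels}, have a sign $\pm1$ or $0$ and are either alive or dead. (These attributes are piecewise constant, and we ignore finite sets of labels.) The string is tiled, in order, by intervals of positive length, the \emph{territories} of the fans of the family. The alive labels in the territory of $\al$ have the sign of $\al$ and total length $|\al|$, and we identify them, in order, with the points $\tau\in[0,|\al|]$. At stage $0$, dead labels have sign $0$. The rules for the first family are as follows.

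At a splitting at $\tau=m$, the territory is cut at the leftmost point that has alive length $m$ on its left in the territory.

At an interaction, we unite the territories of $\al'$ and $\al''$ and insert, at the \emph{right} end of the union, a segment of newly \emph{born} labels of signed length $\al-\al'-\al''$. If this number is $0$, we insert a dead segment of sign $0$ instead. Then, as long as the territory contains alive labels of both signs, we kill equal lengths of alive labels on the two sides of a change of sign, until one of the two adjacent runs is exhausted. Each incoming fan thus loses only an initial and a terminal part of its alive labels. By reflection, new $2$-labels are inserted at the \emph{left} end.

We regard all labels as points of the final strings. The \emph{hull} $J(\al)$ is the convex hull there of the territory of $\al$. For an interval $I$ of labels, let $A_n(I)$ be the signed length of its labels alive at stage $n$. Let $B_n(I)$ be the signed length of its labels born during the first $n$ moves. We denote interactions by $d,e$, write $e<d$ if $e$ is earlier, and attach the subscript $d$ to the fans involved in $d$.

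\begin{lemma}\label{l:lab}
{\rm(a)} Suppose each end of $I$ is an endpoint of a territory, or a limit of alive labels, at stage $n$. Then $A_k(I)=A_0(I)+B_k(I)$ for all $k\le n$.

{\rm(b)} If the fan of a $1$-label is to the left of the fan of a $2$-label, it remains so.

{\rm(c)} Let $e<d$. Unless $J(\al_e)$ lies to the left of $J(\al_d)$, all $2$-labels born at $d$ precede all those born at $e$.

{\rm(d)} If $e\ne d$ and $J(\al''_e)$ overlaps $J(\al''_d)$, then $J(\beta'_e)$ does not overlap $J(\beta'_d)$.
\end{lemma}

\begin{proof}
(a) The convex hull of two sets killed together contains only dead labels. No territory endpoint is ever placed inside it, so nothing is inserted there. Hence it lies inside or outside $I$, and the two sets contribute $0$.

(b) This is clear from the definition of the moves.

(c) Suppose some label of $\al_d$ precedes some label $y$ of $\al_e$. By (b), the $2$-labels born at $e$ are to the right of $y$, and so of $\al_d$, just after $d$. The $2$-labels born at $d$ precede all others that are then to the right of $\al_d$.

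(d) Let $e<d$. After $e$, the labels of $\beta'_e$ are to the right of those of $\al''_e$. Just before $d$, they are therefore to the right of $\al''_d$, whereas $\beta'_d$ is to its left.
\end{proof}

For the $i$-th string, let $kh^i_k$ be the supremum of $\sum_{m\le k}\max_n|A_n(I_m)|$ over non-overlapping intervals $I_1,\dots,I_k$. Let $h^{i,0}$ be defined in the same way with $n=0$ only. We put $h=h^1+h^2$ and $h^0=h^{1,0}+h^{2,0}$, and define $n(\vep)$, $H$ and $G$ from this $h$. If some $i$-fans, taken at arbitrary stages, have non-overlapping hulls, then
\begin{equation}\label{e:kth}
\text{the $k$-th largest of their absolute strengths is at most $h^i_k$.}
\end{equation}

\section{The variation of new waves}

\begin{theorem}\label{t:pat}
Suppose the leftmost state $u_L$ of a pattern and the number $\|h^0\|$ are sufficiently small. Then any finite sequence of moves can be carried out, all states remain within $C\|h^0\|$ of $u_L$, and
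\[
\|h\|\le2\|h^0\|,\qquad|h|_p\le2|h^0|_p,\qquad h^i_k\le h^{i,0}_k+CG_k .
\]
Moreover, for non-overlapping intervals $I_1,\dots,I_k$ of either string,
\begin{equation}\label{e:born}
\sum_{m\le k}\max_n|B_n(I_m)|\ls kG_k .
\end{equation}
\end{theorem}

The proof rests on a lemma, for which we need some more terms. At each stage, $v$ and $\rho$ are functions of the alive $1$-labels, and we extend them by $0$ to all other $1$-labels. A splitting does not change them. Let $\delta_d$ be the change of $\rho$ at an interaction $d$. The total jump of $z$ is preserved, so by Lemma~\ref{l:fan}(b),
\begin{equation}\label{e:Bd}
\text{the $2$-labels born at $d$ have signed length $-\textstyle\int\delta_d$.}
\end{equation}

A \emph{cut} is a set $\Cc$ of interactions which, together with $d$, contains every $e<d$ such that $J(\al_e)$ overlaps $J(\al_d)$. Unions and intersections of cuts are cuts, and so are the sets $\{e:e\le d\}$. Let $v_\Cc(y)$ and $\rho_\Cc(y)$ be the values at the label $y$ after its last interaction in $\Cc$, or the initial values if there is none. Then $\rho_\Cc=\rho_\varnothing+\sum_{d\in\Cc}\delta_d$.

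Let $\Cc\subset\Cc'$ be cuts. An \emph{entering fan} is an incoming $1$-fan $\vfi$ of some $d\in\Cc'\setminus\Cc$ which is a piece of an initial fan or of a fan $\al_e$ with $e\in\Cc$.

Entering fans have non-overlapping hulls. Indeed, let $\vfi$ enter at $d$, and let $\vfi'$ enter no earlier. If $\vfi'$ comes from an initial fan, or from $\al_e$ with $e<d$, then just before $d$ it is part of a fan different from $\vfi$. If $e\ge d$, an overlap would force $d\in\Cc$.

We attach two numbers to an entering fan $\vfi$. The \emph{drift} $\theta_\vfi$ is the largest distance between the value of $(w,\zeta)$ at a label in $\vfi$ and its value at the same label, still alive, in a fan $\al_d$ with $d\in\Cc'\setminus\Cc$. A \emph{packet} is the set of labels corresponding to a $\tau$-interval of $\vfi$, provided they all die in $\Cc'\setminus\Cc$ and no territory endpoint is ever placed inside their convex hull after $\vfi$ enters. We let $\pi_\vfi$ be the greatest length of a packet.

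\begin{lemma}\label{l:key}
There is a constant $C_1$ such that, for all cuts $\Cc\subset\Cc'$,
\[
\|\rho_{\Cc'}-\rho_\Cc\|_{L^1}\le C_1\int(v_{\Cc'}-v_\Cc)+C\sum_{\vfi\ \rm entering}\bigl(|\vfi|^2\pi_\vfi+|\vfi|^3\theta_\vfi\bigr).
\]
\end{lemma}

The right-hand side does not depend on the number of interactions, and its first term telescopes. We prove the lemma after deducing the theorem from it.

\begin{proof}[Proof of Theorem~\ref{t:pat}]
In Steps 1--4 we assume that $\|h\|$ and all states are small, and prove \eqref{e:born} for the second string. As $G$ is nonincreasing, it suffices to treat a partition of the string into intervals $I_1,\dots,I_N$. We number them from right to left.

1. For $0<\omega<1$, let $x_d(\omega)$ be the $2$-label at relative position $\omega$ in the segment born at $d$. By Lemma~\ref{l:lab}(c), the sets
\[
\Cc(x,\omega)=\{d:x_d(\omega)>x\},\qquad\Cc_m(\omega)=\{d:x_d(\omega)\in I_1\cup\dots\cup I_m\}
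\]
are cuts. Let $X_m(\omega)$ be the maximum of $\|\rho_\Cc-\rho_{\Cc_{m-1}(\omega)}\|_{L^1}$ over the cuts $\Cc$ between $\Cc_{m-1}(\omega)$ and $\Cc_m(\omega)$. Set
\[
\bar X_m=\int_0^1X_m\,d\omega,\qquad\Omega=\sup_\omega\sum_mX_m(\omega)<\infty .
\]
Adjoining to $\Cc_{m-1}(\omega)$ those elements of $\Cc_m(\omega)$ that occur up to a given stage produces one of these cuts. So \eqref{e:Bd} gives $|B_n(I_m)|\le\bar X_m$ for all $n$. For the same reason,
\begin{equation}\label{e:dd}
\|\delta_d\|_{L^1}\le2X_m(\omega)\quad\text{if}\quad x_d(\omega)\in I_m .
\end{equation}
We have to show that $\Omega\ls NG_N$.

Fix $\omega$, and insert a maximizing cut between $\Cc_{m-1}(\omega)$ and $\Cc_m(\omega)$ for each $m$. This gives an increasing chain of cuts with $2N$ links, and we apply Lemma~\ref{l:key} to each link. At the last stage, $\int v\ls H$ by \eqref{e:kth}. Thus
\begin{equation}\label{e:tel}
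\sum_mX_m(\omega)\ls H+\sum_{\rm links}\ \sum_\vfi\bigl(|\vfi|^2\pi_\vfi+|\vfi|^3\theta_\vfi\bigr).
\end{equation}

2. \emph{The packets.} Choose one longest packet for each entering fan of each link. These packets are pairwise disjoint sets. We claim that any $L$ of them have total length at most $2Lh_{2L}$.

When its fan enters, a packet consists of all alive labels in its convex hull, and nothing is inserted there afterwards. So this hull meets no other packet whose fan enters at the same move or later. The endpoints of the $L$ hulls determine fewer than $2L$ intervals, and by what was just said, each of them meets at most one packet. The length of that intersection is $|A_n|$ of the interval for a suitable $n$. This proves the claim.

In each link, list the entering fans by decreasing absolute strength, and let $\Pi_k$ be the sum over all links of the $k$-th numbers $\pi_\vfi$. The claim gives
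\[
\sum_{k\le l}\Pi_k\le4Nl\,h_{4Nl}\le4N\sum_{k\le l}h_{Nk}.
\]
By \eqref{e:kth} and summation by parts,
\begin{equation}\label{e:pk}
\sum_{\rm links}\ \sum_\vfi|\vfi|^2\pi_\vfi\le\sum_kh_k^2\Pi_k\le4N\sum_kh_k^2h_{Nk}.
\end{equation}

3. \emph{The drifts.} Let $x=x_d(\omega)\in I_m$, and let $\zeta_d(y)$ be the value of $\zeta$ at an alive label $y$ of $\al_d$. Let $Z(x)$ be $z(u_L)$ plus the signed length of the initial $2$-labels preceding $x$. Adding up the jumps of $z$ across the fans on the left of $\al_d$, we get
\[
\zeta_d(y)=Z(x)-\int_0^1\sum_{e<d,\ x_e(\omega')<x}\Bigl(\int\delta_e\Bigr)d\omega'+\int_{\{y'<y\}}\Bigl(\rho_\varnothing+\sum_{e\le d}\delta_e\Bigr).
\]
Now use Lemma~\ref{l:lab}(c). If $e<d$ and $x_e(\omega')<x$, then $\delta_e$ is supported to the left of $y$, so its two contributions cancel. If $e>d$ and $x_e(\omega')>x$, then $\delta_e$ is supported to the right of $y$. Hence
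\[
\Bigl|\zeta_d(y)-Z(x)-\int_0^1\!\int_{\{y'<y\}}\rho_{\Cc(x,\omega')}\,dy'\,d\omega'\Bigr|\le\|\delta_d\|_{L^1}.
\]
The cut $\Cc(x,\omega')$ lies between $\Cc_{m-1}(\omega')$ and $\Cc_m(\omega')$. By \eqref{e:dd}, $\zeta_d(y)$ is therefore within
\[
\osc_{I_m}Z+\bar X_m+2X_m(\omega)
\]
of a number which depends on $y$ and $m$, but not on $d$.

Let $\vfi$ enter at an interaction $d_0$ with $x_{d_0}(\omega)\in I_m$. Put $\beta_\vfi=|\beta'_{d_0}|$ if $\vfi=\al''_{d_0}$, and $\beta_\vfi=0$ otherwise. At $d_0$ itself, $\zeta$ changes by at most $\beta_\vfi+\|\delta_{d_0}\|_{L^1}$.

The value of $w$ at a surviving label $y$ changes at $d$ only if $y$ belongs to $\al''_d$. The change is then minus the jump of $w$ across $\beta'_d$, which is $O(|\beta'_d|^3)$. For the interactions $d>d_0$ of this kind in the same link, the hulls $J(\beta'_d)$ do not overlap. They lie between $x_d(\omega)$ and $x_{d_0}(\omega)$, hence in $I_m$.

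Let $H_m$ be the supremum of $\sum|\beta|^3$ over families of $2$-fans with non-overlapping hulls in $I_m$. We have shown that
\begin{equation}\label{e:th}
\theta_\vfi\ls\osc_{I_m}Z+\bar X_m+X_m(\omega)+H_m+\beta_\vfi .
\end{equation}
The first four terms have sum over $m$ at most $Nh_N+2\Omega+H$. In each link, $\sum_\vfi|\vfi|^3\le H$.

4. \emph{The terms $\beta_\vfi$.} Consider the entering fans, of all links, with $\beta_\vfi\ge\vep$. The interiors of their hulls cover each point at most $2N$ times. By Lemma~\ref{l:lab}(d) and \eqref{e:kth}, they also cover it at most $n(\vep)$ times. A finite family of intervals of multiplicity $l$ splits into $l$ families of disjoint intervals. Therefore
\[
\sum_{\rm links}\ \sum_\vfi|\vfi|^3\beta_\vfi\le H\int_0^\infty\min\{2N,n(\vep)\}\,d\vep=H\sum_{k\le2N}h_k .
\]
Also $H\le NG_N$, because $h_k\le Nh_{Nk}$. Now \eqref{e:tel}--\eqref{e:th} give $\Omega\ls NG_N+H\Omega$. Since $H$ is small, \eqref{e:born} follows.

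5. In computing $A_n(I)$, we may shrink $I$ to the hull of its alive labels. Lemma~\ref{l:lab}(a) and \eqref{e:born} then give $h^i_k\le h^{i,0}_k+CG_k$. By Lemma~\ref{l:seq},
\begin{equation}\label{e:boot}
\|h\|\le\|h^0\|+C\|h\|^3,\qquad|h|_p\le|h^0|_p+C\|h\|^2|h|_p .
\end{equation}
Both norms are finite, since the strings have finite length.

We remove the smallness assumption by induction on the number of moves. Suppose $\|h\|\le2\|h^0\|$ so far. Then all states are within $C(h_1+H)\ls\|h^0\|$ of $u_L$, so the next move can be made. It creates labels of total alive length $O(h_1)$, and so increases $kh_k$ by $O(h_1)$. The new norm $\|h\|$ is thus $O(\|h^0\|)$, and \eqref{e:boot} improves this to $2\|h^0\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:key}]
Write $v_0,\rho_0$ for $v_\Cc,\rho_\Cc$ and $v_1,\rho_1$ for $v_{\Cc'},\rho_{\Cc'}$. Fix a shock of an entering fan $\vfi$, identify its alive labels with $0<\tau<\sigma$, and set $\theta=\theta_\vfi$, $\pi=\pi_\vfi$.

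We follow these labels, in chronological order, through the interactions of $\Cc'\setminus\Cc$ and the splittings of the resulting fans. The new territory endpoints divide $[0,\sigma]$ into \emph{cells}. The labels of a cell stay in one fan, nothing is inserted among them, and they die from the two ends of the cell. So the alive ones form an interval, whose closure we call the \emph{core} of the cell. A new division point belongs to a core and is an interior contact point of the current fan.

Let $\mathcal N$ consist of $0$, $\sigma$, the division points and the zeros of $v_1$. The latter include all points that die. Put $\mu=\sup_{\mathcal N}v_0$.

1. Let $\psi(\tau)=v_0(\tau)+\kappa\tau^2$, where $\kappa=C_2(\theta+\mu)$ and $C_2$ is a large constant. Suppose that, at some moment, $m\in\mathcal N$ belongs to a core $[\tau_1,\tau_2]$ and is an interior contact point of the current fan. We claim that
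\begin{equation}\label{e:max}
\psi(\tau)\le\max\{\psi(\tau_1),\psi(\tau_2)\}+C_3(\tau-m)^2\qquad\text{for }\tau_1\le\tau\le\tau_2 .
\end{equation}

Take $\tilde v$ from Lemma~\ref{l:fan}(d), for the current fan, with $a=\psi'(m)$. This solution of \eqref{e:ode} and the original shock have data at $m$ which differ by $O(\theta+\mu+\kappa\sigma)$. Hence
\[
|\tilde v''-v_0''|\le C_2(\theta+\mu+\kappa\sigma)\le2\kappa ,
\]
and so $\tilde v\le\psi-\psi(m)$. Let $a\ge0$, the other case being symmetric. Lemma~\ref{l:fan}(d) yields
\[
\psi(\tau_2)\ge\psi(m)+a(\tau_2-m)/2 .
\]
Note that $|\psi''|\ls1$. If $\tau-m\le(\tau_2-m)/2$, Taylor's formula at $m$ gives \eqref{e:max}. Otherwise $\tau\in[m,\tau_2]$ and $\tau_2-m<2(\tau-m)$, and \eqref{e:max} follows by comparing $\psi$ with its chord on $[m,\tau_2]$.

2. We show that
\begin{equation}\label{e:mu}
\mu\ls\sigma^2\theta+\sigma\pi .
\end{equation}
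Let $l$ be the length of the set of points of $[0,\sigma]$ that are dead at a given moment. We prove by induction that, at all ends of cells and all dead points,
\begin{equation}\label{e:ind}
\psi\le\kappa\sigma^2+C\sigma\pi+C_3\pi l .
\end{equation}
By continuity, this bound then holds at the ends of the cores as well.

For a new division point, use \eqref{e:max} with $\tau=m$. Now let $\tau$ die. It is joined to an end $m$ of its cell by dead points. These form a packet, so $|\tau-m|\le\pi$. If $m\in\{0,\sigma\}$, then \eqref{e:ind} follows from $|v_0'|\ls\sigma$. Otherwise, go back to the moment when $m$ was created. The points $m$ and $\tau$ were then in one core, and $l$ has since grown by at least $|\tau-m|$. So \eqref{e:ind} follows from \eqref{e:max}.

The remaining points of $\mathcal N$ are contact points in the interior of final cores, and \eqref{e:max} applies to them too. Thus $\mu\le C_2(\theta+\mu)\sigma^2+C\sigma\pi$. As $\sigma$ is small, this is \eqref{e:mu}.

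3. Let $(\tau_1,\tau_2)$ be a component of $\{v_0>\mu\}$, of length $L$. It misses $\mathcal N$, so its labels end up as consecutive points of one shock. Put $g=v_1-v_0$ and $Y=\|g\|_\infty+L\|g'\|_\infty$, with norms on $[\tau_1,\tau_2]$. By \eqref{e:ode}, $|g''|\ls\theta+Y/L$. Since $g(\tau_1),g(\tau_2)\ge-\mu$, comparison of $g$ with its chord gives
\[
Y\le2\bigl(|g(\tau_1)|+|g(\tau_2)|\bigr)+2L^2\|g''\|_\infty\le\frac4L\int_{\tau_1}^{\tau_2}g+8\mu+6L^2\|g''\|_\infty .
\]
As $L$ is small, $LY\le8\int_{\tau_1}^{\tau_2}g+C(L\mu+L^3\theta)$.

On this interval, $v_0\le\mu+CL^2$. By the formula for $\rho$ in \eqref{e:ode},
\[
|\rho_1-\rho_0|\ls|g|+v_0\min\{1,\theta+Y/L\}\ls Y+\mu+L^2\theta .
\]
So, for a sufficiently large constant $C_1$,
\[
\int_{\tau_1}^{\tau_2}|\rho_1-\rho_0|\le C_1\int_{\tau_1}^{\tau_2}(v_1-v_0)+C(L\mu+L^3\theta).
\]

For all other labels involved in $\Cc'\setminus\Cc$, we use
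\[
|\rho_1-\rho_0|\le C_1(v_1+v_0)=C_1(v_1-v_0)+2C_1v_0 .
\]
Here $v_0\le\mu$ on the rest of our shock, and $v_0=0$ outside the shocks of entering fans. Summing over all components and all shocks, and using \eqref{e:mu}, we obtain the lemma.
\end{proof}

\chapter{Decay of the approximate variation}

\section{The random choice scheme}

Let $\Delta$ be a small power of $2$. The grid points are $(t_n,x_j)=(n\Delta/2,j\Delta)$ with $n+j$ even, and $u(0,j)=u_0(x_j)$. Let $\Theta(n,j)$ be independent and uniformly distributed in $(-2,2)$.

To define $u(n+1,j)$, take the Riemann solution from $u(n,j-1)$ to $u(n,j+1)$, which we regard as located at $x_j$. Choose the state at the contact point which separates the speeds $s<\Theta(n,j)$ from the others. The fans on the two sides of this point move to $x_{j-1}$ and $x_{j+1}$, respectively. For $t_n\le t<t_{n+1}$, we let $w(t)$ and $z(t)$ be the piecewise linear interpolants of the values at time $t_n$.

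A \emph{trapezoid} $Q$ is the part of the grid determined by an interval of grid points at some time, its \emph{base}, up to some later time. Its sides move inwards with speed $2$. The scheme in $Q$ is a sequence of moves applied to the pattern on the base: we split at the chosen states and let the fans between consecutive chosen states interact. Fans that leave $Q$ stay in the pattern, untouched. A smaller trapezoid inherits the labels of a larger one, those dead on its base being given sign $0$.

Let $\osc Q$ be the diameter of the set of all states in the fans of $Q$, and let $b_1(Q)$ be the maximum of $|\partial_w\lambda_1|$ on this set. Let $\Gamma_i(Q)$ be the supremum of $\sum D$ over families of $i$-fans of $Q$, pieces included, whose hulls do not overlap.

\begin{lemma}\label{l:trap}
Suppose $|u|$ and $[u]=[w]+[z]$ are small on the base of $Q$. Then the scheme is defined in $Q$, and Theorem~\ref{t:pat} applies with $h^{1,0}_k\ls h_k(w)+[u]^3/k$. On each time slice, $h_k(w(t))\ls h^1_k+[u]^3/k$. Furthermore,
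\[
\osc Q\ls[u],\qquad\Gamma_1(Q)\ls b_1(Q)\|h^1\|^3\ls b_1(Q)\bigl([w]+[u]^3\bigr)^3 .
\]
\end{lemma}

\begin{proof}
Up to a constant, the grid values of $w$ differ from the partial sums of the strengths of the $1$-fans by a sequence of variation $O(\sum D(\beta))=O(\sum|\beta|^3)$. On the base, this is $O([u]^3)$ by Lemmas~\ref{l:fan}(a), \ref{l:dual} and~\ref{l:seq}. At later times it is $O(H)$. Monotone interpolation of a sequence multiplies $\nu_k$ by at most $4$. Now apply Theorem~\ref{t:pat}, Lemma~\ref{l:fan}(b) and \eqref{e:kth}.
\end{proof}

From now on, all trapezoids lie in a fixed one to which this lemma applies. We write $o_\Delta$ for a quantity that tends to $0$ in probability as $\Delta\to0$, all other parameters being fixed. A statement holds \emph{with high probability} if its probability tends to $1$.

Let $(\eta,q)$ be a pair of Lipschitz functions. Let $\Pi(n,j)$ be the integral of $q(u)'-s\,\eta(u)'$ along the Riemann solution at $x_j$, from left to right. The probability that $\Theta>s$ is $(2-s)/4$. Hence
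\begin{multline}\label{e:LF}
\eta(n+1,j)-\tfrac12\bigl(\eta(n,j-1)+\eta(n,j+1)\bigr)\\
+\tfrac14\bigl(q(n,j+1)-q(n,j-1)\bigr)=\tfrac14\Pi(n,j)+m(n,j),
\end{multline}
where $m(n,j)$ has conditional mean $0$ and $|m(n,j)|\ls|u(n,j+1)-u(n,j-1)|$.

At each time, $\sum_j|m|^3\ls1$, and so $\sum_jm^2=O(\Delta^{-1/3})$ by H\"older's inequality. For bounded coefficients $c(n,j)$ known at time $t_n$, the martingale $\Delta\sum c\,m$ thus has variance $O(\Delta^{2/3})$. By Doob's inequality, it is $o_\Delta$ uniformly in time.

A \emph{path} is a sequence of grid points $(n,j_n)$ with $j_{n+1}=j_n\pm1$. It is \emph{adapted} if its course up to time $t_n$, including whether it has ended, is known at time $t_n$. We define the flux through it by
\[
\Phi(j)=\Delta\sum_n\bigl(\tfrac12q(n,j_n)-(j_{n+1}-j_n)\,\eta(n+1,j_{n+1})\bigr).
\]
Given adapted paths $j\le j'$, let $M$ be the integral of $\eta$ between them, computed by the trapezoidal rule. Summing \eqref{e:LF} over the region between the paths, we obtain, uniformly in the final time,
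\begin{equation}\label{e:bal}
M_{\rm final}+\Phi(j')-\Phi(j)=M_{\rm initial}+\frac\Delta2\sum\Pi+o_\Delta .
\end{equation}

Finally, the two families separate. Uniformly over all labels and all times $t<t'$,
\begin{equation}\label{e:sep}
\begin{gathered}
\text{$1$-labels move to the left, and $2$-labels to the right,}\\
\text{by at least $(t'-t)/2-o_\Delta$.}
\end{gathered}
\end{equation}
Indeed, all speeds in $1$-fans are less than $-0.9$. So a $1$-label cannot pass the walk which steps to the right exactly when $\Theta\le-0.9$. This walk has independent steps and mean speed $-0.9$. Apply Hoeffding's inequality to the $O(\Delta^{-3})$ choices of starting point and duration.

\section{The lifetime of a peak}\label{s:peak}

We first approximate $w$ by a function which obeys the maximum principle exactly.

\begin{lemma}\label{l:W}
Given $Q$ and $\sigma>0$, there is a function $W$ on the grid points of $Q$, whose values at time $t_n$ are known at that time, with the following properties:

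{\rm(a)} $W(n+1,j)$ lies between $W(n,j-1)$ and $W(n,j+1)$;

{\rm(b)} $|W-w|\le\sigma/2+C\Gamma_2(Q)$;

{\rm(c)} $W$ changes its value $O(\sigma^{-3})$ times on the base.
\end{lemma}

\begin{proof}
On the base, use the approximation from the proof of Lemma~\ref{l:dual} with $\vep=\sigma/2$. Next, we can write
\[
w(n+1,j)=(1-k)\,w(n,j-1)+k\,\bigl(w(n,j+1)-g\bigr),\qquad0\le k\le1 .
\]
Here $g$ is the jump of $w$ across the part of the $2$-fan on the right of the chosen state, and $k<1$ only if the whole $2$-fan is on the right. Define $W(n+1,j)$ by the same formula without $g$.

Then $w-W$ is an average, over backward paths, of the error on the base minus the sum of the numbers $g$ crossed. Followed forward in time, such a path never passes a $2$-label from left to right. So the $2$-fans it crosses have non-overlapping hulls, and $\sum|g|\ls\Gamma_2(Q)$.
\end{proof}

We call $Q$ \emph{$\sigma$-good} if $\Gamma_2(Q)\le c_0\sigma$, where $c_0$ is chosen so that $|W-w|\le\sigma$. Otherwise $Q$ is \emph{$\sigma$-bad}.

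An \emph{upcrossing} of a level $a$ is a pair of neighbouring grid points with $W\le a$ at the left one and $W>a$ at the right one. Downcrossings are defined symmetrically. We place a crossing at the point where the linear interpolant of $W$ equals $a$.

By (a), the values of $W$ at time $t_{n+1}$ are values of the interpolant at time $t_n$, one from each linear piece. Between two consecutive ones, that interpolant crosses each intermediate level exactly once. Thus every crossing descends from a unique crossing of the same level and direction at the previous time. This correspondence is injective and preserves the order of crossings of all levels. In particular, the left points of the descendants of a crossing on the base form an adapted path, and so do the right points.

The next lemma is the only place where we use the second derivative in \eqref{e:N}.

\begin{lemma}\label{l:peak}
Let $j\le j'\le j''$ be adapted paths starting on the base of $Q$. Suppose that, during a time $T$, we have $w\le a$ on $j$ and $j''$, and $w\ge a+3\sigma$ on $j'$. Then
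\begin{equation}\label{e:peak}
T\sigma^2\kappa\ls\int_{\rm base}(w-a)_+\,dx+\Delta\sum D(\beta)+o_\Delta
\end{equation}
with $\kappa=\sigma$. The integral, and the sum over the $2$-fans at all times, are taken between $j$ and $j''$. One may take $\kappa=b$ if $|\partial_w\lambda_1|\ge b$ at all states of $Q$ and $\osc Q\le cb$.
\end{lemma}

\begin{proof}
1. Let $z_0$ be the value of $z$ at the left end of the base. Let $(\eta_\xi,q_\xi)$ be the entropy pair that vanishes on the line $w=\xi$ and has $\eta_\xi=w-\xi$ on the line $z=z_0$. Multiplying it by the indicator of $\{w>\xi\}$, we get a Lipschitz pair $(\eta_\xi^+,q_\xi^+)$ with $\eta_\xi^+\asymp(w-\xi)_+$. We claim that $\Pi\le CD(\beta)$ for this pair, where $\beta$ is the $2$-fan of the Riemann solution.

On a $1$-fan, $\{w>\xi\}$ is an initial or a terminal interval. Integrate the expression in Lemma~\ref{l:fan}(c) by parts over it. The boundary term, if there is one, is $-|\partial_1\eta_\xi|\,v\le0$. The remaining integral is nonpositive because $D^2\eta_\xi(e_1,R)=\partial_1^2w(0)+o(1)>0$, by \eqref{e:cvx}.

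On a $2$-fan, the contact points contribute nothing, since $v'=0$ almost everywhere on them. A shock contributes the jump of $q^+_\xi-s\eta^+_\xi$ between its end states. This is $0$ if $w\le\xi$ at both ends. If $w>\xi$ at both ends, it is $O(\int v)$ by Lemma~\ref{l:fan}(c). In the remaining case, $|w-\xi|\ls\int v$ at both ends by Lemma~\ref{l:fan}(b), and the jump is again $O(\int v)$. This proves the claim.

2. Let $\xi\in\{a,a+\sigma,a+2\sigma,a+3\sigma\}$. The fluxes through $j$ and $j''$ vanish. The flux $\Phi_\xi$ through $j'$ is that of the smooth pair $(\eta_\xi,q_\xi)$. Equality \eqref{e:bal} for $j,j'$ bounds $\Phi_\xi$ from above, and for $j',j''$ it bounds $\Phi_\xi$ from below. So $|\Phi_\xi|$ is at most a constant times the right-hand side of \eqref{e:peak}.

On the line $z=z_0$ we have $q_\xi=\int_\xi^w\lambda_1(\cdot,z_0)$. Therefore, at the states of $Q$ and for $k=2,3$,
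\[
\partial_\xi^k\eta_\xi=O(\osc Q),\qquad\partial_\xi^kq_\xi=-\partial_w^{k-1}\lambda_1(\xi,z_0)+O(\osc Q).
\]
If $\partial_w^2\lambda_1(0)\ne0$, the third difference of $\Phi_\xi$ in $\xi$, with step $\sigma$, has absolute value at least $cT\sigma^3$. Under the last assumption of the lemma, the second difference has absolute value at least $cT\sigma^2b$. If $\partial_w\lambda_1(0)\ne0$, that assumption holds with $b\asymp1$.
\end{proof}

The same proof applies to the Riemann invariant $\tilde w=-w+Cw^2$, which also satisfies \eqref{e:cvx} for large $C$.

By a \emph{square} we mean a dyadic square $S=[t_0,t_0+r]\times I$ in the $(t,x)$-plane. Let $\hat S$ be the trapezoid between times $t_0-r$ and $t_0+r$ whose base is concentric with $I$ and has length $11r$. We call $S$ good or bad according as $\hat S$ is.

\begin{lemma}\label{l:sq}
Fix $S$, $0<\sigma\le1$ and $\Lambda\ge1$. With high probability, if $S$ is $\sigma$-good and $\kappa$ is admissible for $\hat S$ in Lemma~\ref{l:peak}, then
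\[
V_{8\sigma}(w(t),I)\ls V_{\Lambda\sigma}(w,\text{\rm base of }\hat S)+\Lambda^2/\kappa\qquad\text{for }t_0\le t\le t_0+r .
\]
\end{lemma}

\begin{proof}
Divide the base into $m$ blocks by stopping whenever $w$ has changed by $4\Lambda\sigma$. By Lemma~\ref{l:dual}, $\Lambda\sigma(m-1)\le V_{\Lambda\sigma}(w,\text{base})$. At time $t$, cut $I$ into at most $m$ intervals so that all crossings in one interval descend from one block. The oscillation of $W$ on each interval is then $O(\Lambda\sigma)$.

A \emph{peak} is a triple $x<x'<x''$ with $W(x')\ge\max\{W(x),W(x'')\}+7\sigma$. Subdivide our intervals further by stopping whenever a peak has been completed, and let $l$ be the total number of stops. On each of the resulting $m+l$ or fewer pieces, $W$ is within $7\sigma$ of a function which first decreases and then increases, namely its running minimum from the two ends. By Lemma~\ref{l:Ch}(b),
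\[
V_{8\sigma}(w(t),I)\le V_{7\sigma}(W(t),I)\ls\Lambda\sigma(m+l).
\]

Each of the $l$ peaks contains, for some $a'\in\sigma\Zb$, an upcrossing of $a'$, then an upcrossing of $a'+5\sigma$, and then a downcrossing of $a'$. Their ancestors give three paths as in Lemma~\ref{l:peak}, with $a=a'+\sigma$ and $T\ge r$. By Lemma~\ref{l:W}(c), these paths belong to a family of adapted paths whose size is bounded independently of $\Delta$. So \eqref{e:peak} holds for all peaks at once.

The regions of different peaks have no fan in common. Their bases do not overlap, and $w-a\ls\Lambda\sigma$ on each base. Adding the inequalities \eqref{e:peak}, we get
\[
l\,r\sigma^2\kappa\ls\Lambda\sigma r+r\,\Gamma_2(\hat S)+o_\Delta .
\]
Hence $l\ls\Lambda/(\sigma\kappa)$, and the lemma follows.
\end{proof}

\section{Doubling the length scale}\label{s:dbl}

Given a small $A>0$, let $K_i=A^{3/2}$ if the $i$-th field satisfies \eqref{e:gn}, and $K_i=A^{3/4}$ otherwise. Let $\mathcal A(\ell)$ be the set of all functions $u:\Rb\to\Rb^2$ such that $|w|,|z|\le A$ and
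\[
V_\vep(w,I)\le K_1\vep^{1-p},\qquad V_\vep(z,I)\le K_2\vep^{1-p}
\]
for all $\vep>0$ and all intervals $I$ of length $\ell$.

\begin{proposition}\label{p:dbl}
Assume \eqref{e:N}. There are $A_0,c_1>0$ with the following property. Let $A\le A_0$ and $u_0\in\mathcal A(1)$, and suppose that $\int_I|u_0|^2\le c_1A^4$ for all unit intervals $I$. Then \eqref{e:cl} has an entropy solution for $0\le t\le1$ with
\[
u(1)\in\mathcal A(2).
\]
Moreover, $|u|\ls A$, and $V_\vep(u(t),I)\ls\vep^{1-p}$ for all $t$ and all unit intervals $I$.
\end{proposition}

\begin{proof}
We work in the trapezoid $Q_0$ with base $[-20,20]$ and $0\le t\le2$. Everything applies equally to its integer translates. The proof is divided into six steps.

1. \emph{Bounds valid for every choice of $\Theta$.} On the base, Lemmas~\ref{l:Ch} and~\ref{l:dual} give $|h(w)|_p^p\ls K_1$ and $[u]^p\ls A^{3/4}$. By Lemma~\ref{l:trap}, Theorem~\ref{t:pat} and Lemma~\ref{l:seq},
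\begin{equation}\label{e:apr}
|G|_p^p\ls A^{9/4},\qquad|h^i|_p^p\ls K_i,\qquad V_\vep(w(t))\ls K_1\vep^{1-p},
\end{equation}
the last bound holding on every time slice of $Q_0$.

Also $\Gamma_i(Q_0)\ls b_i(Q_0)K_i$, and $b_i(Q_0)\ls\sup|u|$ if \eqref{e:gn} fails. Lemma~\ref{l:W} now yields $\sup|u|\ls A+A^{3/2}+A^{3/4}\sup|u|$. Therefore
\begin{equation}\label{e:Gam}
\sup|u|\ls A,\qquad\Gamma_1(Q_0)+\Gamma_2(Q_0)\ls A^{3/2}.
\end{equation}

2. \emph{With high probability, $|w(1)|\le A$ at the grid points of $[-3,3]$.} Apply \eqref{e:bal} to the pair $(E,F)$ and the sides of $Q_0$. By Lemma~\ref{l:fan}(c) and the inequality $|F|\le2E$,
\begin{equation}\label{e:L2}
\int_{-5}^5|u(1)|^2dx+\Delta\sum D(\beta)\ls c_1A^4+o_\Delta ,
\end{equation}
where the sum is over all $2$-fans up to time $1$.

Let $\sigma=A/20$. By \eqref{e:Gam}, $Q_0$ is $\sigma$-good. Suppose $w(1)>A$ at a grid point of $[-3,3]$. By \eqref{e:L2}, there are grid points with $|w(1)|\le\sigma$ on both sides of it. So $W$ has an upcrossing of $2\sigma$, then an upcrossing of $10\sigma$, and then a downcrossing of $2\sigma$. Lemma~\ref{l:peak} with $a=4\sigma$ gives
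\[
\sigma^3\ls c_1A^4/\sigma+o_\Delta .
\]
This is false if $c_1$ is small. The case $w(1)<-A$ is excluded in the same way, using $-W$ and $\tilde w=-w+O(A^2)$.

3. \emph{Good and bad squares.} Consider squares of side $r\le1/8$ in $[\frac14,\frac32]\times[-5,5]$. For $S=[t_0,t_0+r]\times I$, put
\[
\Vc_\sigma(S)=\int_{t_0}^{t_0+r}V_{8\sigma}(w(t),I)\,dt .
\]
The bases of the trapezoids $\hat S$ in one row have bounded overlap. By Lemma~\ref{l:sq}, Lemma~\ref{l:Ch}(b) and \eqref{e:apr}, with high probability every family of $\sigma$-good squares of side $r$ satisfies
\begin{equation}\label{e:good}
\sum\Vc_\sigma(S)\ls K_1(\Lambda\sigma)^{1-p}+\Lambda^2\sum r/\kappa(\hat S).
\end{equation}
We claim that, with high probability, the $\sigma$-bad squares of side $r$ satisfy
\begin{equation}\label{e:bad}
\sum\Vc_\sigma(S)\ls\frac{A^{3/2}r}\sigma\,K_1\sigma^{1-p}+1 .
\end{equation}

Starting from the left end $y_0$ of the first string, let $y_{k+1}$ be the first point with $\max_n|A_n([y_k,y_{k+1}])|=\sigma$. By \eqref{e:apr}, there are $O(K_1\sigma^{-p})$ such points. On an interval containing $l$ of them, the function $y\mapsto A_n([y_0,y])$ has $\sigma$-variation at most $\sigma l$.

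Let $X_k(t)$ be the location of the first label $\ge y_k$ that exists at time $t$. Enlarge $I$ by one grid step on each side, and call the result $I^+$. Then
\[
V_\sigma(w(t),I)\le\sigma\,\#\{k\ge1:X_k(t)\in I^+\}+C\sum_{\beta\text{ in }I^+}D(\beta).
\]
The last term contributes $O(1)$ to \eqref{e:bad}. So it suffices to show that each $X_k$ visits enlarged bad squares in only $O(A^{3/2}/\sigma)$ rows.

Choose one visited bad square in each such row. Let two of them, $S$ and a later $S'$, be more than $C$ rows apart. By \eqref{e:sep}, $S'$ is not further to the right than $S$. Again by \eqref{e:sep}, all $2$-labels of $\hat S$ are to the right of $\hat S'$ during its whole time span. So the hulls of the $2$-fans of $\hat S$ do not overlap those of $\hat S'$. Hence $\sum\Gamma_2(\hat S)\ls\Gamma_2(Q_0)\ls A^{3/2}$ over the chosen squares. Each term exceeds $c_0\sigma$, and \eqref{e:bad} follows.

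4. \emph{Most squares contain little dissipation.} Let $\mathcal R=[\frac12,1]\times[-4,4]$ and $\gamma=1/128$. We claim that, for each small $r$, with high probability,
\begin{equation}\label{e:most}
\Gamma_1(\hat S)+\Gamma_2(\hat S)\ls r^{1+\gamma}\quad\text{for all but $O(r^{\gamma-2})$ squares $S\subset\mathcal R$ of side $r$.}
\end{equation}
It suffices to treat $\Gamma_1$. For any square $S$, let $S^*$ be the concentric, $30$ times larger one, and let $S^*_t$ be its slice at time $t$.

Divide $\mathcal R$ into squares $U$ of side $r_1\asymp r^{1/8}$. Apply Lemma~\ref{l:trap} to a trapezoid of size $O(r_1)$ containing $U^*$. By the superadditivity of $[\,\cdot\,]^3$, we get $\sum(\osc U^*)^3\ls1$ in each row. So the squares with $\osc U^*>r_1^{1/4}$ have total area $O(r_1^{1/4})=O(r^\gamma)$, and we discard them.

Call a remaining $U$ \emph{nonlinear} if $|\partial_w\lambda_1|\ge r_1^{1/8}$ at all states of $U^*$. Otherwise,
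\begin{equation}\label{e:flat}
|\partial_w\lambda_1|\ls r_1^{1/8}\asymp r^{2\gamma}\quad\text{at all states of }U^* .
\end{equation}

Let $\mathcal S$ be the set of squares of side $r$ in the nonlinear squares $U$. For a dyadic $\vep=8\sigma\le r^{1/4}$, cover the sets $S^*$, $S\in\mathcal S$, by squares of side $r_2\asymp\sigma^{5/4}$. These are much smaller than $r_1$, so for them we may take $\kappa=r_1^{1/8}\gtrsim\sigma^{1/16}$. Use \eqref{e:good} with $\Lambda=\sigma^{-1/8}$, together with \eqref{e:bad} and Lemma~\ref{l:Ch}(b). As the sets $S^*$ have bounded overlap and $p<3$, we get
\begin{equation}\label{e:GN}
\sum_{S\in\mathcal S}\int V_\vep(w(t),S^*_t)\,dt\ls(\Lambda\sigma)^{-2}+\frac{\Lambda^2}{r_2\kappa}+\frac{r_2}{\sigma^3}+\frac\sigma{r_2}\ls\vep^{-7/4}.
\end{equation}

Let $[w]_*$ be defined like $[w]$, but with the sum restricted to $\vep\le r^{1/4}$. By Minkowski's inequality and \eqref{e:GN},
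\[
\sum_{S\in\mathcal S}\int[w(t)|_{S^*_t}]_*^3\,dt\ls\Bigl(\sum_{\vep\le r^{1/4}}\vep^{4/3}\vep^{-7/6}\Bigr)^{3/2}\ls r^{1/16}.
\]
Only finitely many of the estimates \eqref{e:GN} are needed here, since by \eqref{e:apr} the tail of the series is uniformly small. For the set of all squares of side $r$ in $\mathcal R$, superadditivity gives
\[
\sum_S\int[u(t)|_{S^*_t}]^3\,dt\ls1 .
\]

Apply Markov's inequality to the last two bounds. Apart from $O(r^{\gamma-2})$ exceptions, each $S=[t_0,t_0+r]\times I$ has a time $t\in[t_0-2r,t_0-r]$ at which, on $S^*_t$,
\[
[u]^3\ls r^{1-\gamma},\qquad\text{and also}\quad[w]_*^3\ls r^{1+\gamma}\quad\text{if }S\in\mathcal S .
\]
The oscillation of $w$ on $S^*_t$ is then less than $r^{1/4}$, so $[w]=[w]_*$. The trapezoid with base $S^*_t$ contains $\hat S$, and we apply Lemma~\ref{l:trap} to it. If $S\in\mathcal S$, we get $\Gamma_1(\hat S)\ls r^{1+\gamma}+r^{3(1-\gamma)}$. Otherwise, by \eqref{e:flat}, $\Gamma_1(\hat S)\ls r^{2\gamma}r^{1-\gamma}$. This proves \eqref{e:most}.

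5. \emph{The approximate variation at time $1$.} Fix a dyadic $\sigma\le A$ and put
\[
\Vc=\int_{1/2}^1V_{8\sigma}(w(t),[-4,4])\,dt .
\]
We estimate $\Vc$ by means of \eqref{e:good}, \eqref{e:bad} and Lemma~\ref{l:Ch}(b), for two partitions of $\mathcal R$. Each gives, with high probability, a bound of the form
\begin{equation}\label{e:V}
\Vc\ls(\Lambda^{1-p}+A^{1/2})K_1\sigma^{1-p}+\Lambda^2Y+1 .
\end{equation}

First use squares of side $r\asymp\sigma/A$. This gives \eqref{e:V} with $Y=A\sigma^{-2}$. If the first field satisfies \eqref{e:gn}, then $\kappa\asymp1$, and we may take
\[
Y=A/\sigma\le A^{p-1}\sigma^{1-p}.
\]

Next choose $r'\asymp\sigma^{1/(1+\gamma)}$ so that the bound in \eqref{e:most} is at most $c_0\sigma$. Keep the $\sigma$-good squares of side $r'$. Divide the others, of total area $O(r'^\gamma)$, into squares of side $\sigma$. This gives \eqref{e:V} with
\[
Y=\frac1\sigma\Bigl(\frac1{r'}+\frac{r'^\gamma}\sigma\Bigr)\asymp\sigma^{-2+1/129}.
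\]
So, if \eqref{e:gn} fails for the first field, we may take
\[
Y=\sigma^{-2}\min\{A,\sigma^{1/129}\}\le A^{4/5}\sigma^{-2+1/645}\le A^{4/5}\sigma^{1-p}.
\]
In both cases $Y+1\ls A^{1/20}K_1\sigma^{1-p}$.

Choose $t\in[\frac12,1]$ with $V_{8\sigma}(w(t),[-4,4])\le2\Vc$. Let $n$ and $n'$ be the stages at times $t$ and $1$. Let $y$ run through the endpoints of the territories of the $1$-fans that determine $w(1)$ on $[-2,2]$. By Lemma~\ref{l:lab}(a),
\[
A_{n'}([y_0,y])=A_n([y_0,y])+(B_{n'}-B_n)([y_0,y]).
\]
Labels move with speed at most $2$. So the first term on the right runs, in order, through values of the interpolated partial sums of strengths on $[-4,4]$ at time $t$. By \eqref{e:born}, \eqref{e:apr} and Lemma~\ref{l:dual}, the second term has $\sigma$-variation $O(A^{9/4}\sigma^{1-p})$. At both times, the partial sums differ from $w$ by a function of variation $O(\Gamma_2(Q_0))$. Altogether,
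\[
V_{9\sigma}(w(1),[-2,2])\ls(\Lambda^{1-p}+\Lambda^2A^{1/20})K_1\sigma^{1-p}.
\]
Now fix a large constant $\Lambda$, and then a small $A_0$. We obtain, with high probability,
\begin{equation}\label{e:fin}
V_{9\sigma}(w(1),[-2,2])\le K_1(18\sigma)^{1-p}.
\end{equation}

6. \emph{Passage to the limit.} We have a countable list of requirements, each met with high probability. These are Step~2 and \eqref{e:fin}, for both families, all dyadic $\sigma\le A$ and all integer translates, and the smallness of the martingales $\Delta\sum c\,m$ for $c$ in countable dense sets of test functions of $x$ and of $(t,x)$. Choose $\Delta_k\to0$ and values of $\Theta$ so that each requirement holds for large $k$, the martingales tending to $0$. Let $u_k$ be the corresponding approximations.

By Lemma~\ref{l:fan}(c), $\Pi=0$ for the pairs $(u_i,f_i)$, and $\Pi\le0$ for $(E,F)$. Multiply \eqref{e:LF} by a test function and sum by parts. We see that $u_k$ satisfies the equation and the entropy inequality up to errors tending to $0$. In the same way, for test functions $\phi(x)$,
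\[
\int(u_k(t)-u_k(t'))\phi\,dx=O_\phi(|t-t'|)
\]
up to an error tending to $0$ uniformly in $t,t'$.

By \eqref{e:apr} and Lemma~\ref{l:Ch}(c), a subsequence converges pointwise on $\Rb$ at all rational times. It then converges weakly at all times. By Lemma~\ref{l:Ch}(c) again, the time slices lie in a compact subset of $L^1_{\rm loc}$. So the convergence is strong at each time, and the limit $u$ is continuous in $L^1_{\rm loc}$. It is therefore an entropy solution. Since $u_0$ is regulated, $u(0)=u_0$ almost everywhere.

The bounds \eqref{e:apr} and \eqref{e:Gam} pass to the limit by Lemma~\ref{l:Ch}(c). So do Step~2 and \eqref{e:fin}, and these give $u(1)\in\mathcal A(2)$.
\end{proof}

\chapter{The existence theorem}

\section{Initial data of small amplitude}

We can now state and prove our main result.

\begin{theorem}\label{t:main}
Let $f$ be smooth near $0\in\Rb^2$, let $Df(0)$ have distinct real eigenvalues, and assume \eqref{e:N}. Let $(E,F)$ be any entropy pair with $D^2E(0)>0$. There are $\delta_0,C>0$ such that, for every measurable $u_0$ with $\|u_0\|_\infty\le\delta_0$, problem \eqref{e:cl} has a global entropy solution $u$. It satisfies
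\[
\|u\|_\infty\le C\|u_0\|_\infty^{1/2}
\]
and, with $p=3-1/1000$,
\begin{equation}\label{e:reg}
V_\vep(u(t),[x,x+t])\le C\vep^{1-p}\qquad\text{for all }t>0,\ x\in\Rb,\ \vep>0 .
\end{equation}
In particular, $u(t)$ is a regulated function for every $t>0$.
\end{theorem}

\begin{proof}
1. Let $\delta=\|u_0\|_\infty>0$ and $A=C_0\delta^{1/2}$, where $C_0$ is a large constant. Given a dyadic $\ell>0$, replace $u_0$ by its means over the intervals $[k\ell,(k+1)\ell)$. The resulting step function $u_0^\ell$ belongs to $\mathcal A(\ell)$. Indeed, its $\vep$-variation on an interval of length $\ell$ is $O(\delta)$ and vanishes for $\vep\ge C\delta$, while $\delta^p$ is much smaller than $A^{3/2}$.

Put $\ell_j=2^j\ell$ and $T_j=\ell_j-\ell$. Suppose an entropy solution $u^\ell$ with data $u_0^\ell$ has been constructed up to time $T_j$, and that $u^\ell(T_j)\in\mathcal A(\ell_j)$. Integrate the entropy inequality over a trapezoid with base at time $0$. Since $|F|\le2E$ and $T_j\le\ell_j$, every interval $I$ of length $\ell_j$ satisfies
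\[
\int_I|u^\ell(T_j)|^2dx\le C\delta^2\ell_j\le c_1A^4\ell_j ,
\]
provided $C_0$ is large. Proposition~\ref{p:dbl}, rescaled by $\ell_j$, continues the solution to time $T_{j+1}$, with $u^\ell(T_{j+1})\in\mathcal A(\ell_{j+1})$. By induction, $u^\ell$ is global, $|u^\ell|\ls A$, and \eqref{e:reg} holds uniformly in $\ell$.

2. Let $\ell\to0$. By the equation, the functions $u^\ell$ are weakly equicontinuous in time. By Lemma~\ref{l:Ch}(c), a subsequence converges in $L^1_{\rm loc}$ at every time, as in Step~6 above. The limit $u$ satisfies the equation, the entropy inequality and both estimates. It is continuous in $L^1_{\rm loc}$ for $t>0$, and weakly continuous at $t=0$.

For every test function $\phi\ge0$, the entropy inequality for $u^\ell$ gives, in the limit,
\[
\int E(u(t))\phi\,dx\le\int E(u_0)\phi\,dx+O_\phi(t).
\]
Since $E$ is uniformly convex, $u(t)\to u_0$ in $L^2_{\rm loc}$ as $t\to0$.
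\end{proof}

\begin{corollary}
If $u_0$ in Theorem~\ref{t:main} has period $L$ and mean value $\bar u$, then $u$ can be chosen $L$-periodic in $x$, and
\[
\|u(t)-\bar u\|_\infty\le C(L/t)^{1/p}\qquad\text{for }t\ge L .
\]
\end{corollary}

\begin{proof}
By scaling, let $L=1$. Choose the variables $\Theta$ independent within one period and repeat them periodically. In each application of Proposition~\ref{p:dbl}, this multiplies the variances of the martingales by a factor independent of $\Delta$, and changes nothing else. So the solution is periodic, and its mean is $\bar u$. By \eqref{e:reg} and Lemma~\ref{l:Ch}(a),(b), $\osc u(t)\le2\vep+C\vep^{1-p}/t$. Take $\vep=t^{-1/p}$.
\end{proof}

\section{Examples illustrating Theorem~\ref{t:main}}

\begin{example}
Consider the equations of one-dimensional elasticity, or of isentropic flow in Lagrangian coordinates:
\[
a_t-b_x=0,\qquad b_t-\Sigma(a)_x=0,\qquad\Sigma'(0)>0 .
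\]
The speeds are $\pm\Sigma'(a)^{1/2}$. So \eqref{e:N} holds exactly when $\Sigma''(0)$ and $\Sigma'''(0)$ do not both vanish. The theorems of \cite{GL} and \cite{BCM} require $\Sigma''(0)\ne0$. This fails for every odd stress law, such as that of a shear wave.

For the hardening law $\Sigma(a)=a+a^3$, bounded solutions were obtained in \cite{DP}, where $a\Sigma''(a)>0$ is assumed for $a\ne0$. The softening law $\Sigma(a)=a-a^3$ is outside the scope of \cite{BCM}, \cite{DP} and \cite{Glass}. Theorem~\ref{t:main} applies to both.
\end{example}

\begin{example}
Condition \eqref{e:N} cannot simply be omitted, even for one of the fields. The following is a simple version of the blow-up found in \cite{BCGJ}. Consider
\[
a_t+(a^2/2)_x=0,\qquad b_t+(b+a^2-\tfrac23a^3)_x=0 .
\]
The speeds are $a$ and $1$, so the second field is linearly degenerate. Put $z=b+a^2$, $E=a^2+z^2$ and $F=\frac23a^3+z^2$. Every bounded weak solution satisfies
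\begin{equation}\label{e:ex}
z_t+z_x=(a^2)_t+(\tfrac23a^3)_x .
\end{equation}
The entropy inequality thus reads $(\partial_t+\partial_x)(z+z^2)\le0$. If $|z|<1/2$, it follows that both sides of \eqref{e:ex} are nonpositive. By \cite{DOW}, this single inequality makes $a$ the Kruzhkov solution of Burgers' equation.

Let $0<\delta<1/8$ and $z(0)=0$. For $k\ge1$, let $a(0)=\delta$ on $2^{-k}(\frac34,1)$ and $a(0)=-\delta$ on $2^{-k}(1,\frac32)$. Let $a(0)=0$ elsewhere. The shock at $x=2^{-k}$ is stationary and undisturbed until time $2^{-k}/4\delta$.

By \eqref{e:ex}, along the line $x=t-\vep$ the function $z$ drops by $\frac43\delta^3$ at each shock with $2^{-k}\ge\vep$. The number of such shocks met before a given positive time tends to infinity as $\vep\to0$. Hence there is no entropy solution with $|z|<1/2$ on any time interval, however small $\delta$ is.
\end{example}

\begin{remark}
We make no claim about uniqueness, and the value of $p$ has not been optimized. The scalar equation $u_t+(u^3)_x=0$ suggests that $p=2$ is the natural exponent. If the first nonzero derivative of $\lambda_i$ along $r_i$ has order $k\ge3$, the corresponding exponent is $p=k$. This is outside the range of Theorem~\ref{t:pat}, and our method leaves such fields open.
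\end{remark}

\begin{thebibliography}{99}

\bibitem{BB} S.~Bianchini and A.~Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann.\ of Math.\ 161 (2005), 223--342.

\bibitem{BCM} S.~Bianchini, R.~M.~Colombo and F.~Monti, \emph{$2\times2$ systems of conservation laws with $L^\infty$ data}, J.\ Differential Equations 249 (2010), 3466--3488.

\bibitem{BM} S.~Bianchini and S.~Modena, \emph{Quadratic interaction functional for general systems of conservation laws}, Comm.\ Math.\ Phys.\ 338 (2015), 1075--1152.

\bibitem{BCGJ} C.~Bourdarias, A.~P.~Choudhury, B.~Guelmame and S.~Junca, \emph{Entropy solutions in $BV^s$ for a class of triangular systems involving a transport equation}, SIAM J.\ Math.\ Anal.\ 54 (2022); arXiv:2402.16820.

\bibitem{Chan} Z.~A.~Chanturiya, \emph{The modulus of variation of a function and its application in the theory of Fourier series}, Soviet Math.\ Dokl.\ 15 (1974), 67--71.

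\bibitem{CFK} J.~Cheng, C.~Faile and S.~G.~Krupa, \emph{The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d convex integration}, arXiv:2601.01349.

\bibitem{Ch} V.~V.~Chistyakov, \emph{The approximate variation to pointwise selection principles}, arXiv preprint, October 2019.

\bibitem{Daf} C.~M.~Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{DOW} C.~De~Lellis, F.~Otto and M.~Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart.\ Appl.\ Math.\ 62 (2004), 687--700.

\bibitem{DP} R.~J.~DiPerna, \emph{Convergence of approximate solutions to conservation laws}, Arch.\ Rational Mech.\ Anal.\ 82 (1983), 27--70.

\bibitem{Fr} D.~Fra\v nkov\'a, \emph{Regulated functions}, Math.\ Bohem.\ 116 (1991), 20--59.

\bibitem{Glass} O.~Glass, \emph{$2\times2$ hyperbolic systems of conservation laws in classes of functions of bounded $p$-variation}, arXiv:2405.02123.

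\bibitem{Gl} J.~Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm.\ Pure Appl.\ Math.\ 18 (1965), 697--715.

\bibitem{GL} J.~Glimm and P.~D.~Lax, \emph{Decay of solutions of systems of nonlinear hyperbolic conservation laws}, Mem.\ Amer.\ Math.\ Soc.\ 101 (1970).

\bibitem{HJ} B.~Haspot and S.~Junca, \emph{Fractional $BV$ solutions for $2\times2$ systems of conservation laws with a linearly degenerate field}, arXiv:2004.02471.

\bibitem{IL} T.~Iguchi and P.~G.~LeFloch, \emph{Existence theory for hyperbolic systems of conservation laws with general flux-functions}, Arch.\ Ration.\ Mech.\ Anal.\ 168 (2003), 165--244.

\bibitem{Liu77} T.-P.~Liu, \emph{The deterministic version of the Glimm scheme}, Comm.\ Math.\ Phys.\ 57 (1977), 135--148.

\bibitem{Liu81} T.-P.~Liu, \emph{Admissible solutions of hyperbolic conservation laws}, Mem.\ Amer.\ Math.\ Soc.\ 240 (1981).

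\bibitem{Mar} E.~Marconi, \emph{Regularity estimates for scalar conservation laws in one space dimension}, J.\ Hyperbolic Differ.\ Equ.\ 15 (2018), 623--691.

\bibitem{PT} B.~Perthame and A.~E.~Tzavaras, \emph{Kinetic formulation for systems of two conservation laws and elastodynamics}, Arch.\ Ration.\ Mech.\ Anal.\ 155 (2000), 1--48.

\bibitem{Tal} L.~Talamini, \emph{Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems}, arXiv:2606.23497.

\end{thebibliography}

\end{document}
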